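\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\def\Z{\mathbb{Z}}
\def\Q{\mathbb{Q}}
\def\F{\mathbb{F}}
\def\f{\mathfrak{f}}
\def\m{\mathfrak{m}}
\def\DD{\mathcal{D}}
\def\NN{\mathcal{N}}
\def\lp{(\!(}
\def\rp{)\!)}
\def\la{\langle\!\langle}
\def\ra{\rangle\!\rangle}
\def\ctimes{\mathbin{\hat\otimes}}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Ker}{Ker}
\DeclareMathOperator{\Frac}{Frac}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\ord}{ord}

\begin{document}

\title{Homological dimension of parafree groups and Lie algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
It is proved that all parafree groups, and all parafree Lie algebras over a field, have homological dimension at most two. In particular, the pronilpotent completion of a free group has no homology above degree two. In the finitely generated case, the second homology is shown to vanish and the cohomological dimension to be at most two. This proves the strong form of Baumslag's Parafree Conjecture and its analogue for Lie algebras over a field.
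\end{abstract}

\maketitle

\section{Introduction}

\subsection*{Historical remarks.}
Following G.~Baumslag \cite{Baumslag}, a residually nilpotent group $P$ is called {\it parafree} if some homomorphism $F\to P$ from a free group induces isomorphisms $F/\gamma_c(F)\cong P/\gamma_c(P)$ for all $c$. Here $\gamma_c$ denotes the lower central series. The rank of $F$ is called the {\it rank} of $P$. Parafree Lie algebras are defined in the same way. The {\it Parafree Conjecture} asserts that $H_2(P,\Z)=0$ for every finitely generated parafree group $P$. Its strong form adds that the cohomological dimension of $P$ is at most two (see \cite{Cochran}, \cite{IMZ}).

Without finite generation the second homology can be large. If $F$ is free of finite rank at least two, then its pronilpotent completion $\hat F=\varprojlim F/\gamma_c(F)$ is parafree of the same rank \cite{BS}, and $H_2(\hat F,\Z)$ is uncountable by a theorem of A.~K.~Bousfield \cite{Bousfield}. S.~O.~Ivanov, R.~Mikhailov and A.~Zaikovskii \cite{IMZ} showed that some countable parafree groups have $H_2\neq0$. Their Theorem A is an explicit countable parafree Lie algebra in characteristic $2$ with $H_2\ne0$. Their Theorem B says that the completion $\hat\f_\Z$ of the free Lie ring of rank two has cohomological dimension greater than two. These results are lower bounds, and as far as we know no upper bound has been available. Whether $H_3(\hat F,\Z)=0$ is listed as an open problem in \cite{BIM}.

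Later work on the finitely generated case has pointed in both directions. Ivanov and V.~Lopatkin \cite{IL} found a finitely generated parafree augmented associative algebra of infinite cohomological dimension. V.~Ionin and Mikhailov \cite{IoM} recently found finitely generated parafree associative algebras and Lie rings with $H_2\neq 0$. For groups that are assumed to have cohomological dimension two, S.~Fisher and K.~Klinge \cite{FK} and Fisher, M.~Linton and P.~S\'anchez-Peralta \cite{FLS} gave equivalent forms of the conjecture. The strong form is known for one-relator groups, see \cite{Koch}.

\subsection*{Homological dimension.}
Our first result gives the optimal upper bound for the homological dimension. It needs no finiteness assumption.

\medskip

\noindent{\bf Theorem A.} {\it Let $P$ be a parafree group, a parafree Lie algebra over a field, or the pronilpotent completion of a free Lie ring of finite rank. Then $H_n(P,M)=0$ for all $n\geq3$ and all $P$-modules $M$.}

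\medskip

Thus $\hat F$, $\hat\f_\Z$ and the countable examples of \cite{IMZ} all have homological dimension exactly two. In particular $H_3(\hat F,\Z)=0$.

\subsection*{The Parafree Conjecture.}
Our second result shows that no example as in \cite[Theorem A]{IMZ} can be finitely generated, over any field, and that the same holds for groups.

\medskip

\noindent{\bf Theorem B.} {\it Let $P$ be a finitely generated parafree group and $\Bbbk=\Z$, or a finitely generated parafree Lie algebra over a field $\Bbbk$. Then $H_2(P,\Bbbk)=0$, and the trivial module $\Bbbk$ has a resolution of length at most two by finitely generated projective modules. In particular, the strong form of the Parafree Conjecture is true.}

\medskip

\noindent{\bf Corollary.} {\it Finitely generated parafree groups are finitely presented, coherent and virtually free-by-cyclic. Countable parafree groups, and parafree Lie algebras of countable dimension over a field, have cohomological dimension at most three.}

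\medskip

Finite presentability answers another question of Baumslag (see \cite{IoM}). Neither theorem extends to all parafree Lie rings, because the examples in \cite{IoM} have nonzero torsion in $H_2$.

Both theorems come from one vanishing statement, Theorem \ref{main}. Let $P$ have finite rank, let $U$ be its group algebra or enveloping algebra over a field, and let $R$ be the completion of $U$ at the augmentation ideal. Then
$$\Tor_i^U(R,M\otimes R)=0\qquad\text{for all $i\geq1$ and all $U$-modules $M$.}$$
We first prove this with a division ring of fractions of $U$ in place of $R$. Next we pass to rings $B_c$ of power series with bounded coefficients, one for each quotient $P/\gamma_c(P)$. The ring $R$ maps to $B_c$ by comultiplication. Finally we show that the rings $B_c$ together detect the vanishing of $R$-modules.

Several ingredients have predecessors. The series rings of \S\ref{series} go back to A.~Eizenbud and A.~Lichtman \cite{EL}, \cite{Lichtman}, and rings of this kind were applied to parafree groups in \cite{FK}. The use of series with coefficients in a module to bound weak dimension is due to A.~Jaikin-Zapirain and Linton \cite{JL}. Ultraproducts of Ore division rings and the condition $\Tor_1(D,D)=0$ appear in \cite{JZ}. Lemma \ref{kernel} is in the spirit of the inertia theorem of G.~Bergman and P.~M.~Cohn \cite{Cohn}; see also \cite{JS}. The last step in the proof of Theorem B adapts the argument that a flat ideal of finite type in a commutative domain is invertible \cite{Zaf}.

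We do not determine the cohomological dimension of $\hat F$. We also do not decide whether finitely generated parafree Lie algebras over a field are finitely presented.

\section{Proofs}

In \S\S\ref{series}--\ref{bounded}, $K$ is an arbitrary field, and $P$ is a parafree group or a parafree Lie algebra over $K$ of finite rank $d\geq2$. We do not assume that $P$ is finitely generated. We write $U(G)$ for the group algebra or the enveloping algebra of $G$ over $K$, and $I$ for an augmentation ideal. Set
$$U=U(P),\qquad H_c=U(P/\gamma_c(P)).$$
The ring $H_c$ is a Noetherian domain. Here and below, Noetherian means left and right Noetherian, and $\Frac$ denotes the Ore division ring of fractions. We fix a nonprincipal ultrafilter $\omega$ on the set of integers $c\geq2$.

Modules are left modules and vectors are rows, unless stated otherwise. Unlabelled tensor products are over $K$, and a tensor product of $P$-modules carries the diagonal action. We use three standard facts. The algebra $U$ is free on both sides over $U(G)$ for $G\leq P$. There is an isomorphism $M\otimes(U\otimes_{U(G)}Y)\cong U\otimes_{U(G)}(M\otimes Y)$. The tensor product of a free module with any module is free.

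Let $a_1,\dots,a_d\in P$ be the images of the free generators. Put $x_i=a_i-1$ for groups and $x_i=a_i$ for Lie algebras. Since $U/I^n$ depends only on $P/\gamma_n(P)$, the completion $\varprojlim U/I^n$ is the ring of noncommutative power series
$$R=K\la X\ra,\qquad X=\{x_1,\dots,x_d\}.$$
Its maximal ideal is $\m=\bigoplus Rx_i=\bigoplus x_iR$, and $\ord$ denotes the $\m$-adic order. We have $\gr R=K\langle X\rangle=U(\f)$, where $\f$ is the free Lie algebra over $K$ on $X$.

\subsection{Division rings of series}\label{series}
Refine the lower central series to a chain $P=P_0\supset P_1\supset\cdots$ in which each $P_k/P_{k+1}$ is infinite cyclic, or one-dimensional, and is generated by the image of an element $t_k$. Then $[P,P_k]\subseteq P_{k+1}$, and the intersection of the chain is trivial.

\begin{definition}
An {\it algebra of level $k$} is a $K$-algebra $A$ with an action of $P$ by automorphisms (derivations, in the Lie case) and a $P$-equivariant homomorphism $U(P_k)\to A$. Each element of $P_k$ is required to act as conjugation by (commutator with) its image.
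\end{definition}

Let $A$ have level $k+1$. The action of $t_k$ on $A$ defines a ring $A[t_k]$ of skew Laurent polynomials in the group case, and of differential polynomials in the Lie case. For example, $U(P_{k+1})[t_k]=U(P_k)$. Let $A\lp t_k^{-1}\rp\supseteq A[t_k]$ be the corresponding ring of series $\sum_{i\leq n}\alpha_it_k^i$.

An element of $P$ sends $t_k$ into $P_{k+1}t_k$ in the group case and into $P_{k+1}$ in the Lie case. So the action of $P$ extends to $A[t_k]$ without raising degrees, and then uniquely to a continuous action on $A\lp t_k^{-1}\rp$. Both rings become algebras of level $k$. By iteration, an algebra $A$ of level $k$ gives algebras of level $j\leq k$,
$$A[j,k]=A[t_{k-1}]\cdots[t_j]\ \subseteq\ A\lp j,k\rp=A\lp t_{k-1}^{-1}\rp\cdots\lp t_j^{-1}\rp.$$
Their elements are formal sums of ordered monomials in the $t_i$ with coefficients in $A$. The following properties follow by induction on $k-j$.
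\begin{itemize}
\item[(a)] Both constructions are functorial, and morphisms act coefficientwise.
\item[(b)] Take the leading coefficient of a series with respect to $t_j$, then $t_{j+1}$, and so on. If the result is a unit of $A$, then the series is invertible.
\item[(c)] If $A'$ has level $j$, then every morphism $A\to A'$ of algebras of level $k$ extends to a morphism $A[j,k]\to A'$ of algebras of level $j$.
\end{itemize}
Put $\NN_{j,k}=U(P_k)\lp j,k\rp$. The inclusion $U(P_k)\subseteq U(P_{k+1})\lp t_k^{-1}\rp$ gives $\NN_{j,k}\subseteq\NN_{j,k+1}$. Set $\NN_j=\bigcup_k\NN_{j,k}$.

\begin{lemma}\label{novikov}
The ring $\NN_j$ is a division ring.
\end{lemma}
\begin{proof}
Take a nonzero element, and for large $k$ let $u_k\in U(P_k)$ be its leading coefficient in $\NN_{j,k}$. Then $u_{k+1}$ is the leading coefficient of $u_k\in U(P_{k+1})[t_k]$.

For groups, the size of the support of $u_k$ does not increase. Once it has stabilized, the support lies in one coset of every $P_l$, so it is a single element. For Lie algebras, the Poincar\'e--Birkhoff--Witt degree drops whenever $u_k\notin U(P_{k+1})$. So eventually $u_k\in\bigcap_lU(P_l)=K$. In both cases $u_k$ is a unit for large $k$, and (b) applies.
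\end{proof}

Let $D_j$ be the division subring of $\NN_j$ generated by $U(P_j)$. It is stable under $P$, so it has level $j$. Set
$$D=D_0,\qquad U_k=D_k[0,k]=D_k\otimes_{U(P_k)}U=U\otimes_{U(P_k)}D_k.$$

\begin{lemma}\label{division}\leavevmode
\begin{enumerate}
\item For $j\leq k$, the ring $D_k[j,k]$ is a Noetherian domain, and
$$\Frac D_k[j,k]=D_j\subseteq D_k\lp j,k\rp.$$
\item We have $D=U_0\supseteq U_1\supseteq\cdots\supseteq U$ and $U_k\cap\NN_{0,k}=U$.
\item The natural map $U\to\prod_\omega\Frac H_c$ to the ultraproduct extends to $D$.
\end{enumerate}
\end{lemma}
\begin{proof}
All the rings in (1) lie in $\NN_k\lp j,k\rp$, and so does $\NN_j=\bigcup_l\NN_{k,l}\lp j,k\rp$. The ring $D_k[j,k]$ is an iterated skew polynomial ring over a division ring, and it is generated by $D_k$ and $U(P_j)$. The ring $D_k\lp j,k\rp$ is a division ring by (b). This gives (1) and the inclusions in (2). An element of $U_k\cap\NN_{0,k}$ is a polynomial with coefficients in $U(P_k)$, so it lies in $U(P_k)[0,k]=U$.

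For (3), let $P_k=\gamma_c(P)$ and regard $K$ as an algebra of level $k$. Then $K[0,k]=H_c$, and the division ring $K\lp0,k\rp$ contains $\Frac H_c$. The augmentation of $U(P_k)$ induces $\NN_{0,k}\to K\lp0,k\rp$. These maps define a homomorphism from $\NN_0$ to the ultraproduct of the rings $K\lp0,k\rp$. It sends $U$, and therefore $D$, into the division subring $\prod_\omega\Frac H_c$.
\end{proof}

\begin{proposition}\label{flatD}
For every $U$-module $M$ and all $j\geq 0$, $i\geq1$,
$$\Tor_i^{U(P_j)}(D_j,M\otimes D_j)=0.$$
\end{proposition}
\begin{proof}
Regard $L_k(M)=M\otimes U(P_k)$ as a $U(P_k)$-bimodule, with the diagonal left action and with the right action on the second factor. Put
$$E_k(M)=D_k\otimes_{U(P_k)}L_k(M)\otimes_{U(P_k)}D_k=D_k\otimes_{U(P_k)}(M\otimes D_k).$$
The groups in the statement are the derived functors of the right exact functor $E_j$ on $U$-modules. So it suffices to show that $E_j$ preserves injections.

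Let $P$ act on all tensor factors, using the given action on $M$. Then the square-zero extensions
$$A_k=U(P_k)\oplus L_k(M),\qquad A'_k=D_k\oplus E_k(M)$$
are algebras of level $k$. There is a natural morphism $A_k\to A_k'$, and $A_{k+1}[t_k]=A_k$. Hence the rings $A_k\lp j,k\rp$ increase with $k$. Their union has the form $\NN_j\oplus\mathcal L(M)$, where $\mathcal L(M)$ is the union of the spaces of series with coefficients in $L_k(M)$. The functor $\mathcal L$ preserves injections. Since $\mathcal L(M)$ is a $D_j$-bimodule containing $L_j(M)$, there is a natural map
$$\theta:E_j(M)\longrightarrow\mathcal L(M).$$
It remains to prove that $\theta$ is injective.

Let $\tau=\sum_l\alpha_lm_l\beta_l\in\Ker\theta$, where $\alpha_l,\beta_l\in D_j$ and $m_l\in M\otimes1$. Choose $k$ so that all $\alpha_l,\beta_l$ lie in $\NN_{j,k}$. Then $\sum\alpha_lm_l\beta_l=0$ in $A_k\lp j,k\rp$, and hence in $A_k'\lp j,k\rp$. By Lemma \ref{division}(1), there are nonzero $s,s'\in D_k[j,k]$ such that all $s\alpha_l$ and $\beta_ls'$ lie in $D_k[j,k]$. The equality
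$$\sum_l(s\alpha_l)m_l(\beta_ls')=0$$
then holds in the subring $A'_k[j,k]$ of $A_k'\lp j,k\rp$. By (c), the natural map $A'_k\to A'_j$ extends to this subring. Therefore $s\tau s'=0$ in $E_j(M)$, and $\tau=0$.
\end{proof}

\begin{corollary}\label{flatUk}
Let $Y$ be a right $U_k$-module and $Y'$ a left $U_k$-module, one of them flat. Then $\Tor_i^U(Y,M\otimes Y')=0$ for all $U$-modules $M$ and all $i\geq1$.
\end{corollary}
\begin{proof}
A flat module is a direct limit of free modules, so we may assume that $Y=U_k$ or $Y'=U_k$. By Shapiro's lemma, the group in question is then
$$\Tor_i^{U(P_k)}(D_k,M\otimes Y')\quad\text{or}\quad\Tor_i^{U(P_k)}(Y,M\otimes D_k).$$
Both $Y$ and $Y'$ are free over $D_k$, so Proposition \ref{flatD} applies.
\end{proof}

\subsection{Modules over the ring of power series}
The statements of this subsection also hold for right modules, with symmetric proofs. The first lemma is well known \cite{Cohn}.

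\begin{lemma}\label{semifir}
Let $J\subseteq R^n$ be a submodule. A finite subset of $J$ that spans $J/\m J$ generates $J$. If $J$ is finitely generated, then it is free.
\end{lemma}
\begin{proof}
The first claim follows by successive approximation, since $R$ is complete. Suppose that $\sum r_iu_i=0$ is a nontrivial relation between the members of a minimal finite generating set. Let $w$ be a shortest word that occurs in some $r_i$, and write $r_i=\sum_{|w'|=|w|}w'r_{i,w'}$. Then $\sum r_{i,w}u_i=0$, and some $r_{i,w}$ is a unit. This contradicts minimality.
\end{proof}

So $\Tor_2^R=0$. In particular, $\Tor_1^R$ preserves injections in each variable, and submodules of flat $R$-modules are flat.

The $I$-adic completion $\hat H_c$ of $H_c$ is a quotient of $R$. It is classical that $H_c$ embeds in $\hat H_c$ and that
\begin{equation}\label{gr}
\gr\hat H_c=U(\f/\gamma_c(\f))
\end{equation}
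as a quotient of $\gr R=U(\f)$. For Lie algebras this is clear from the grading. We recall the reasons for groups. The embedding holds because $H_c$ is a domain and $I$ has the Artin--Rees property (see the proof of Lemma \ref{flatB}). By the Magnus--Witt theorem, the leading forms of the $t_k-1$ are a basis of $\f$. So the ordered monomials in the $t_k-1$ are a topological basis of $R$. Each element of $\gamma_c(P)$ is a convergent ordered product of powers of those $t_k$ that lie in $\gamma_c(P)$. Hence the kernel of $R\to\hat H_c$ is topologically spanned by the ordered monomials that involve such a $t_k$, which gives \eqref{gr}.

By \eqref{gr}, $\hat H_c$ is a Noetherian domain. Its order function extends to a discrete valuation $v_c$ on $Q_c=\Frac\hat H_c$, and $\gr Q_c\subseteq\Frac U(\f/\gamma_c(\f))$.

\begin{definition}
Let $\mathcal Q=\prod_\omega Q_c$, and put $v((q_c))=\lim_\omega v_c(q_c)\in\Z\cup\{\pm\infty\}$. The elements with $v>-\infty$ form a local ring $\mathcal O$, whose maximal ideal consists of the elements with $v=+\infty$. We denote by $\DD$ the residue division ring of $\mathcal O$.
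\end{definition}

The function $v$ induces a discrete valuation on $\DD$. By \eqref{gr}, the natural map $R\to\mathcal Q$ satisfies $v(r)=\ord(r)$. So $R$ embeds in $\mathcal O$ and in $\DD$.

\begin{lemma}\label{kernel}
Let $J$ be the kernel of an $R$-linear map $R^n\to\DD^r$. Then $J$ has a finite basis that is linearly independent over $\DD$ in $\DD^n$. Consequently, every finitely generated $R$-submodule $M$ of a $\DD$-vector space is finitely presented and satisfies $\Tor_1^R(\DD,M)=0$.
\end{lemma}
\begin{proof}
Let $M$ be the image of the map. Filter $M\subseteq\DD^r$ by the least value of the coordinates. We first claim that
\begin{equation}\label{grtor}
\Tor_1^{K\langle X\rangle}(\gr\DD,\gr M)=0.
\end{equation}
Indeed, $\gr\DD$ embeds in the division ring $\mathcal E=\prod_\omega\Frac U(\f/\gamma_c(\f))$. Apply \S\ref{series} to the parafree Lie algebra $\f$. By Lemma \ref{division}(3), $\mathcal E$ contains the division ring constructed there for $\f$, and is free over it on each side. So Proposition \ref{flatD}, with trivial coefficients, gives $\Tor_1^{K\langle X\rangle}(\mathcal E,\mathcal E)=0$. As $K\langle X\rangle$ is hereditary and $\gr M\subseteq\mathcal E^r$, we obtain \eqref{grtor}.

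Next we lift a presentation of $\gr M$. Let $m_1,\dots,m_n$ be the images of the basis of $R^n$. The graded module $\gr M$ is bounded below. Its components are finite-dimensional, since each term of the filtration contains some $\m^aM$. Choose $m_{n+1},m_{n+2},\ldots\in M$ whose leading forms are a $K$-basis of $\gr M$. Put $w_j=v(m_j)$, or $w_j=0$ if $m_j=0$. Then $w_j\to\infty$.

Filter $\mathcal F=\prod_jRe_j$ by $v(\sum r_je_j)=\min_j(v(r_j)+w_j)$. The rule $e_j\mapsto m_j$ defines a continuous map from $\mathcal F$ to the completion of $\DD^r$. Let $\mathcal J$ be its kernel, so that $J=\mathcal J\cap R^n$. The map $\gr\mathcal F\to\gr M$ is onto, and successive approximation shows that its kernel is $\gr\mathcal J$. This kernel is a graded free $K\langle X\rangle$-module. Choose $f_1,f_2,\ldots\in\mathcal J$ whose leading forms $\bar f_i$ are a basis of it. Only finitely many $v(f_i)$ lie below any given bound, and each element of $\mathcal J$ is a convergent sum $\sum c_if_i$ with $c_i\in R$. By \eqref{grtor}, the $\bar f_i$ are linearly independent over $\gr\DD$.

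Now let $u_1,\dots,u_s\in J$ be linearly independent modulo $\m J$. Write $u_l=\sum_ic_{li}f_i$. We claim that the matrix $(c_{li})$ has rank $s$ modulo $\m$. Otherwise, some nontrivial $K$-linear combination $u$ of the $u_l$ has the form $\sum_hx_hu^{(h)}$ with $u^{(h)}\in\mathcal J$. Since $u\in R^n$ and $\m=\bigoplus x_hR$, each $u^{(h)}$ lies in $R^n$. Then $u\in\m J$, a contradiction. So $(c_{li})$ has an $s\times s$ submatrix that is invertible over $R$.

Suppose that $\sum\alpha_lu_l=0$ with $\alpha_l\in\DD$. The values of the elements $\beta_i=\sum_l\alpha_lc_{li}$ are bounded below, and the partial sums of $\sum\beta_if_i$ tend to zero. If some $\beta_i$ were nonzero, the finitely many terms with the least $v(\beta_i)+v(f_i)$ would give a relation between the $\bar f_i$ over $\gr\DD$. Hence all $\beta_i$ vanish, and so do all $\alpha_l$.

Thus the $u_l$ are independent over $\DD$, and $s\leq n$. For maximal $s$ they generate $J$, by Lemma \ref{semifir}.
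\end{proof}

\begin{corollary}\label{embedding}
The map $U\to R\to\DD$ extends to an embedding $D\subseteq\DD$. In particular, $U$ embeds in $R$.
\end{corollary}
\begin{proof}
By Lemma \ref{division}(3), $D$ embeds in the division subring of $\mathcal Q$ generated by $R$. It suffices to show that this subring lies in $\mathcal O$. Each of its elements is an entry of $S^{-1}$ for some $n\times n$ matrix $S$ over $R$ that is invertible over $\mathcal Q$ (see \cite[Chapter 7]{Cohn}).

Suppose that $S\eta=0$ for a nonzero column $\eta$ over $\DD$. By Lemma \ref{kernel}, the module $\{u\in R^n\mid u\eta=0\}$ is free of rank less than $n$. It contains the rows of $S$, so $S$ factors through $R^{n-1}$. This is impossible over $\mathcal Q$. Hence $S$ is invertible over $\DD$, and therefore over the local ring $\mathcal O$.
\end{proof}

Call an $R$-module $T$ {\it acyclic} if $\DD\otimes_RT=0=\Tor_1^R(\DD,T)$. A quotient of an acyclic module by an acyclic submodule is acyclic.

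\begin{lemma}\label{acyclic}
An acyclic module $T$ is a directed union of submodules of the form $R^n/R^nS$, where $S$ is a square matrix over $R$ that is invertible over $\DD$.
\end{lemma}
\begin{proof}
Any finite subset of $T$ lies in $V=\Ker(T'\to\DD\otimes_RT')$ for some finitely generated $T'\subseteq T$. By Lemma \ref{kernel}, $T'/V$ is finitely presented and $\Tor_1^R(\DD,T'/V)=0$. So $V$ is finitely generated, and the zero map $\DD\otimes_RV\to\DD\otimes_RT'$ is injective. Also $\Tor_1^R(\DD,V)=0$, because $V\subseteq T$. Thus $V$ is acyclic. Writing $V=R^n/J$, we get $\DD\otimes_RJ\cong\DD^n$.

A finite subset of $J$ that is independent modulo $\m J$ extends to a basis of each finitely generated submodule of $J$ containing it, since that submodule is free over a local ring. Such a subset is therefore independent in $\DD\otimes_RJ$. So $\dim J/\m J\leq n$. By Lemma \ref{semifir}, $J$ is free of finite rank. This rank is $n$, and a basis of $J$ gives the rows of $S$.
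\end{proof}

\subsection{Homology with coefficients in the completion}\label{bounded}
Let $\Lambda\supseteq R$ be the valuation ring of $\DD$. Choose $\pi\in\Lambda$ with $v(\pi)=1$, and let $\kappa=\Lambda/\pi\Lambda$. The nonzero one-sided ideals of $\Lambda$ are the ideals $\pi^a\Lambda=\Lambda\pi^a$, so $\Lambda$ is Noetherian.

For a $K$-algebra $A$, put $A\ctimes H_c=\varprojlim_n A\otimes(H_c/I^n)$. Its elements are formal series in a topological basis of $\hat H_c$, with coefficients in $A$.

\begin{definition}
For $c\geq1$, let $B_c\subseteq\DD\ctimes H_c$ be the ring of series with bounded coefficients:
$$B_c=\bigcup_{a\geq 0}\pi^{-a}(\Lambda\ctimes H_c)=\DD\otimes_\Lambda(\Lambda\ctimes H_c)=(\Lambda\ctimes H_c)\otimes_\Lambda\DD.$$
\end{definition}

The comultiplication gives a homomorphism $\Delta:U\to U\otimes H_c$. It sends $g\in P$ to $g\otimes\bar g$ for groups and to $g\otimes1+1\otimes\bar g$ for Lie algebras. We extend it in two ways.
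\begin{itemize}
\item By continuity, it extends to $\Delta:R\to R\ctimes H_c\subseteq B_c$. Composing with the augmentation of $H_c$ gives the identity of $R$. Composing with the augmentation of $R$ gives the projection $R\to\hat H_c$.
\item If $P_k=\gamma_c(P)$, then by (c) it extends to $\Delta:U_k\to U_k\otimes H_c\subseteq B_c$, with $\Delta(\alpha)=\alpha\otimes1$ for $\alpha\in D_k$. The last inclusion uses Corollary \ref{embedding}.
\end{itemize}
The rings $U$, $R$ and $U_k$ always act on $B_c$ through $\Delta$. Note that $B_1=\DD$.

\begin{lemma}\label{flatB}
If $P_k=\gamma_c(P)$, then $B_c$ is flat over $U_k$ on both sides.
\end{lemma}
\begin{proof}
We show that each of the following maps is flat on both sides:
$$U_k\xrightarrow{\ \Delta\ }U_k\otimes H_c\longrightarrow\DD\otimes H_c\longrightarrow B_c.$$
The maps $u\otimes h\mapsto\Delta(u)(1\otimes h)$ and $u\otimes h\mapsto(1\otimes h)\Delta(u)$ are bijections of $U_k\otimes H_c$. Their inverses are obtained by applying the antipode to the second factor of $\Delta(u)$. So the first extension is free. The second is flat because $\DD$ is a vector space over $D=\Frac U_k$.

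The ring $\Lambda\otimes H_c$ is Noetherian, being an iterated skew polynomial ring over $\Lambda$. Its ideal $\Lambda\otimes I$ is generated by $t_{k-1}-1,\dots,t_0-1$ for groups and by $t_{k-1},\dots,t_0$ for Lie algebras. Each of these elements is central modulo the preceding ones. An ideal of a Noetherian ring with such generators has the Artin--Rees property \cite[\S4.2]{MR}: its adic topology on a finitely generated module induces the adic topology on every submodule. Hence completion is exact on finitely generated modules, where it agrees with tensoring by the completed ring. So $\Lambda\ctimes H_c$ is flat over $\Lambda\otimes H_c$. Inverting $\pi$ shows that the third map is flat.
\end{proof}

\begin{lemma}\label{detect}
Let $T$ be an acyclic $R$-module with $B_c\otimes_RT=0$ for all $c$. Then $T=0$. The same holds for right modules.
\end{lemma}
\begin{proof}
If a matrix $S$ over $R$ is invertible over $\DD$, then $\Delta(S)$ is invertible over $\DD\ctimes H_c$, because its constant term is $S$. So $\Tor_1^R(B_c,R^n/R^nS)=0$. By Lemma \ref{acyclic}, $\Tor_1^R(B_c,-)$ vanishes on all acyclic modules.

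Let $V=R^n/R^nS\subseteq T$ be a submodule as in Lemma \ref{acyclic}. It suffices to show that $V=0$. Since $T/V$ is acyclic, $B_c\otimes_RV$ embeds in $B_c\otimes_RT=0$. So for each $c$ there is a matrix $Y$ over $B_c$ with
$$Y\Delta(S)=1.$$
The matrix $S$ is invertible over $\DD$, hence over $\mathcal O$, and hence over $Q_c$ for some $c$. Fix this $c$ and let $\bar S$ be the image of $S$ over $\hat H_c$. Clearing denominators gives $\bar SS'=h\cdot1$, where $S'$ is a matrix over $\hat H_c$ and $0\neq h\in\hat H_c$.

Let $a\geq0$ be minimal such that $\pi^aY$ has entries in $\Lambda\ctimes H_c$. Suppose that $a>0$. Then the reduction $\bar Y$ of $\pi^aY$ modulo $\pi$ is a nonzero matrix over $\kappa\ctimes H_c$. Since $\m\subseteq\pi\Lambda$, the reduction of $\Delta(S)$ is $\bar S$. Therefore $\bar Y\bar S=0$, and so $\bar Yh=0$. But $\kappa\ctimes H_c$ is a domain, because by \eqref{gr} its associated graded ring is the domain $\kappa\otimes U(\f/\gamma_c(\f))$. This contradiction shows that $a=0$.

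Now apply the homomorphism $\Lambda\ctimes H_c\to\kappa$ to $Y\Delta(S)=1$. It shows that $S$ is invertible modulo $\m$. So $S$ is invertible over $R$, and $V=0$. The proof for right modules is symmetric.
\end{proof}

\begin{theorem}\label{main}
For every $U$-module $M$ and every $i\geq1$,
$$\Tor_i^U(\DD,M\otimes R)=0\qquad\text{and}\qquad\Tor_i^U(R,M\otimes R)=0.$$
\end{theorem}
\begin{proof}
Let $C$ be a chain complex of free $R$-modules, with homology modules $T_i$. Since submodules of flat $R$-modules are flat, there are K\"unneth sequences
$$0\to B_c\otimes_RT_i\to H_i(B_c\otimes_RC)\to\Tor_1^R(B_c,T_{i-1})\to0.$$
Together with Lemma \ref{detect} and $B_1=\DD$, they give the following principle, for left and for right modules: if $B_c\otimes_RC$ is exact in positive degrees for all $c\geq1$, then so is $C$.

Given $b,c\geq1$, let $P_k=\gamma_{\max(b,c)}(P)$. Both $B_b$ and $B_c$ are $U_k$-modules, and one of them is flat by Lemma \ref{flatB}. Corollary \ref{flatUk} gives
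$$\Tor_i^U(B_b,M\otimes B_c)=0\qquad(i\geq1).$$
Let $F_\bullet\to B_b$ be a free resolution of right $U$-modules. Then $F_\bullet\otimes_U(M\otimes R)$ is a complex of free right $R$-modules. Tensoring it over $R$ with $B_c$ gives $F_\bullet\otimes_U(M\otimes B_c)$. By the principle,
$$\Tor_i^U(B_b,M\otimes R)=0\qquad(i\geq1).$$
For $b=1$ this is the first claim. For the second, take a free resolution $G_\bullet\to M\otimes R$ over $U$ and apply the principle to $R\otimes_UG_\bullet$.
\end{proof}

\begin{corollary}\label{hd}
For every $U$-module $M$ we have $\Tor_i^U(D,M)=\Tor_i^U(R,M)=0$ for $i\geq2$, and $\Tor_i^U(K,M)=0$ for $i\geq3$.
\end{corollary}
\begin{proof}
There is an exact sequence $0\to R^d\to R\to K\to0$ of left $R$-modules. Tensor it with $M$ and apply Theorem \ref{main}, noting that $\DD$ is free over $D$. This gives the first claim. The same sequence for right modules then gives the second.
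\end{proof}

\subsection{Proof of Theorem A}
First let the coefficients be vector spaces over $K$, and let $P$ be a parafree group or Lie algebra over $K$ of any rank. Let $F$ be free on two generators $a,b$. The completion $\hat F$ is parafree of rank two. For groups this is proved in \cite{BS}. For Lie algebras it holds because a Lie series of order at least $c$ is a finite sum of brackets $[s,z_2,\dots,z_c]$ with $s\in\hat F$ and $z_i\in\{a,b\}$. So Corollary \ref{hd} gives the claim for $\hat F$.

Homological dimension does not increase on passing to subgroups or subalgebras, and homology commutes with directed unions. It is therefore enough to embed each finitely generated $G\leq P$ in $\hat F$. Since $P$ embeds in the completion of a free object, $G$ embeds in the completion $\hat F'$ of a free object on countably many generators $y_0,y_1,\dots$. Send $y_i$ to the commutator $[a,b,\dots,b]$ with $i$ copies of $b$. The leading forms $[x_1,x_2,\dots,x_2]$ of these commutators have degrees $i+1$ and freely generate a free subalgebra of $K\langle x_1,x_2\rangle$. So the induced substitution of power series is injective: give the $i$-th variable weight $i+1$ and look at the terms of least weight. By the Magnus embedding, $\hat F'\to\hat F$ is injective.

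It remains to treat integral coefficients. If $P$ is a group, we have proved the claim for modules over $\Q$ and over each $\F_p$. The same holds if $P$ is the completion of a free Lie ring of finite rank. Indeed, $P$ and its enveloping ring are flat over $\Z$. So $H_n(P,M)=H_n(P\otimes_\Z K,M)$ for modules over a prime field $K$, and $P\otimes_\Z K$ is a subalgebra of the completed free Lie algebra over $K$.

Extensions and direct limits now give the claim for modules that are torsion as abelian groups. For torsion-free $M$, use $0\to M\to M\otimes_\Z\Q\to M\otimes_\Z\Q/\Z\to0$. Every module is an extension of a torsion-free module by a torsion module. \qed

\subsection{Proof of Theorem B}
A parafree object of rank at most one is abelian and hence free. So let $P$ be finitely generated of rank $d\geq2$.

\begin{lemma}\label{H2}
For every ground field $K$ we have $R\otimes_UI\cong R^d$ and $H_2(P,K)=0$.
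\end{lemma}
\begin{proof}
The $R$-module $R\otimes_UI$ is finitely generated, and its reduction modulo $\m$ is $I/I^2$. By Nakayama's lemma, it is generated by the elements $1\otimes x_i$. The map $R\otimes_UI\to R$ sends them to a basis of $\m$. So this map is injective, $R\otimes_UI\cong R^d$, and $\Tor_1^U(R,K)=0$. By this and Corollary \ref{hd}, both ends of the exact sequence
$$\Tor_2^U(R,K)\to\Tor_2^U(K,K)\to\Tor_1^U(R,K)^d$$
vanish.
\end{proof}

If $P$ is a group, the lemma for $K=\Q$ shows that $H_2(P,\Z)$ is a torsion group. Its elements of order $p$ come from $H_3(P,\F_p)$, which is zero by Theorem A. Hence $H_2(P,\Z)=0$.

The next lemma is the source of the finite resolution.

\begin{lemma}\label{finite}
Let $N\subseteq U^m$ be a subset that spans $D^m$. Then there are $\xi_1,\dots,\xi_s\in N$ with the following property: if $\eta$ is a column over $D$ and $\xi_1\eta,\dots,\xi_s\eta\in U$, then $N\eta\subseteq U$.
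\end{lemma}
\begin{proof}
Choose a matrix $S$ with rows in $N$ that is invertible over $D$. Choose $k$ so that the entries of $S^{-1}$ lie in $\NN_{0,k}$. Since $U_k$ is Noetherian, the $U_k$-module spanned by $N$ is generated by finitely many $\xi_i\in N$. We include the rows of $S$ among them.

If all $\xi_i\eta$ lie in $U$, then $N\eta\subseteq U_k$. Moreover, $\eta=S^{-1}(S\eta)$ has entries in $\NN_{0,k}$. By Lemma \ref{division}(2), $N\eta\subseteq U_k\cap\NN_{0,k}=U$.
\end{proof}

For Lie algebras put $K=\Bbbk$ and $W=U$. For groups put $K=\Q$ and $W=\Z[P]$. In both cases
\begin{equation}\label{integral}
U\cap\Bbbk\la X\ra=W\quad\text{inside }R.
\end{equation}
For groups, this holds because $\F_p[P]$ embeds in $\F_p\la X\ra$ for each prime $p$, by Corollary \ref{embedding}. Thus an element of $\Z[P]$ that is divisible by $p$ in $\Z\la X\ra$ is divisible by $p$ in $\Z[P]$.

Choose generators $g_1,\dots,g_m,a_1,\dots,a_d$ of $P$ with $g_i\in\gamma_2(P)$. They give an exact sequence
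$$0\longrightarrow N\longrightarrow W^{m+d}\longrightarrow W\longrightarrow\Bbbk\longrightarrow0.$$
By Theorem A, the module $N$ is flat, so it embeds in $D\otimes_WN$. We must show that $N$ is finitely generated and projective.

By Corollary \ref{hd}, $D\otimes_WN$ embeds in $D^{m+d}$. The quotient is $D\otimes_UI$, which has dimension $d$ because $\DD\otimes_UI\cong\DD^d$ by Lemma \ref{H2}. So $D\otimes_WN$ has dimension $m$. Each element $g_i-1$ (or $g_i$, in the Lie case) lies in the square of the augmentation ideal of $W$. Hence the projection of $N$ to the first $m$ coordinates contains the rows of a matrix $A$ that is congruent to $1$ modulo the augmentation ideal. This matrix is invertible over $\Bbbk\la X\ra\subseteq\DD$, and hence over $D$. So the projection identifies $N$ with a submodule of $W^m$ such that $D\otimes_WN=D^m$.

Let $D^{(m)}$ be the space of columns, and consider the right $W$-module
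$$N^*=\{\eta\in D^{(m)}\mid N\eta\subseteq W\}.$$
Take $\xi_1,\dots,\xi_s\in N$ as in Lemma \ref{finite}, and include the rows of $A$ among them. Suppose that all $\xi_i\eta$ lie in $W$. Then $N\eta\subseteq U$, and $\eta=A^{-1}(A\eta)$ has entries in $\Bbbk\la X\ra$. By \eqref{integral}, $\eta\in N^*$. We thus have an exact sequence of right $W$-modules
$$0\longrightarrow N^*\longrightarrow D^{(m)}\xrightarrow{\ (\xi_1,\dots,\xi_s)\ }(D/W)^s.$$
Tensoring with the flat module $N$ gives an exact sequence
$$0\longrightarrow N^*\otimes_WN\longrightarrow{\rm Mat}_m(D)\longrightarrow(D^m/N)^s.$$
The last map sends a matrix $Y$ to the classes of the rows $\xi_iY$, so it kills the identity matrix. Therefore the identity matrix is a finite sum $\sum_j\eta_j\nu_j$ with $\eta_j\in N^*$ and $\nu_j\in N$. For every $\xi\in N$ we get
$$\xi=\sum_j(\xi\eta_j)\nu_j,\qquad \xi\eta_j\in W.$$
By the dual basis lemma, $N$ is finitely generated and projective. \qed

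\subsection{Proof of the Corollary}
A finitely generated parafree group of cohomological dimension at most two with $H_2(P,\Z)=0$ is coherent \cite[\S1.1]{FLS} and virtually free-by-cyclic \cite[Remark 6.15]{FK}. By Theorem B these hypotheses always hold. A finitely generated coherent group is finitely presented by definition.

If $P$ is countable, or of countable dimension, then the trivial module has a resolution by countably generated free modules. Its second syzygy is countably presented, and it is flat by Theorem A. A countably presented flat module has projective dimension at most one \cite{Jensen}. So the cohomological dimension of $P$ is at most three. \qed

\end{document}
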